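\documentclass[11pt,a4paper]{article}
\usepackage[margin=27mm]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}

\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\eps}{\varepsilon}
\newcommand{\At}{\mathscr{A}}
\newcommand{\dat}{\mathfrak{d}}
\newcommand{\Lie}{\mathcal{L}}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\scal}{scal}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\divergence}{div}
\DeclareMathOperator{\Metr}{Metr}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\Kr}{Kr}
\renewcommand{\labelenumi}{(\roman{enumi})}
\renewcommand{\proofname}{\textsc{Proof}}

\swapnumbers
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
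\newtheorem{remark}[theorem]{Remark}
\newtheorem{remarks}[theorem]{Remarks}
\newtheorem{facts}[theorem]{Facts}
\newtheorem{plainproblem}[theorem]{The plain problem}
\newtheorem{homproblem}[theorem]{The homotopy class problem}
\newtheorem{extproblem}[theorem]{The extension problem}

\title{\bf Existence and extension of\\ Lorentzian vacuum metrics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
When does a Lorentzian solution of Einstein's vacuum equation, given on a part of a manifold $M$, extend to all of $M$? Let $\dim M\geq4$, and let $A\subseteq M$ be a smoothly bounded closed region whose complement has no relatively compact component. We prove that a vacuum metric given near $A$, with any cosmological constant, extends to a smooth vacuum metric on $M$ whenever it extends as a Lorentzian metric. In fact, every homotopy class of Lorentzian extensions contains a vacuum extension. If $A$ is compact, the resulting spacetime can be made $C^2$-inextendible. For instance, every noncompact connected manifold of dimension $\geq4$ is an inextendible stably causal vacuum spacetime, and every compact connected cobordism with one point removed carries a vacuum metric with arbitrarily prescribed vacuum initial data on its boundary. The extension theorem is false in dimension $3$.
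\end{abstract}

\section*{Preface}

M.~Nardmann's thesis \cite{N1} on prescribed scalar curvature draws its motivation from a question in general relativity: which manifolds carry a Lorentzian metric $g$ that solves the vacuum equation
\begin{equation}\label{E}
\Ric_g-\tfrac12\scal_g\,g+\Lambda g=0
\end{equation}
for a given $\Lambda\in\R$? The thesis sets this question aside as very difficult and studies the trace of \eqref{E} instead. The present article answers the original question for all noncompact connected manifolds of dimension $\geq4$, and thereby also for the compact connected ones with nonempty boundary.

Existence turns out to be a special case of a stronger fact: the vacuum equation satisfies a \emph{relative h-principle} on open manifolds. This may be unexpected, because \eqref{E} is a determined system whose solutions are fixed by their Cauchy data. In dimensions $\geq4$, and for every $\Lambda$, we obtain the following.
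{\it
\begin{itemize}
\item If no component of the complement of a smoothly bounded closed region is relatively compact, then the only obstruction to extending a vacuum metric from that region is the obstruction to extending it as a Lorentzian metric.
\item On a noncompact connected manifold, every connected component of the space of Lorentzian metrics contains a $C^2$-inextendible vacuum metric. In the time-orientable components it can be chosen stably causal.
\item Any two vacuum initial data sets on cobordant closed manifolds are joined by a stably causal vacuum spacetime, diffeomorphic to any given connected cobordism minus one point.
\end{itemize}}

The question for \emph{closed} manifolds remains open; there we solve \eqref{E} only outside a ball. Nor do we claim that our metrics are geodesically complete.

\section*{Conventions and notations}

\begin{itemize}
\item Manifolds are smooth, Hausdorff and second countable, and have no boundary unless we say so. Metrics are smooth unless we say otherwise. A manifold is \emph{open} if it has no compact component. \emph{Near $A$} means \emph{on some neighbourhood of $A$}.
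\item We fix $\Lambda\in\R$ and, except in Section \ref{three}, a dimension $n=m+1\geq4$. A \emph{vacuum metric} is a metric of signature $(-,+,\dots,+)$ which solves \eqref{E}. As in \cite{N1}, $\Metr_1(M)$ is the space of Lorentzian metrics on $M$ with the compact-open $C^\infty$-topology.
\item A \emph{domain} in $M$ is a closed subset which is a smooth codimension-$0$ submanifold with boundary. It may be empty or disconnected. A domain $A$ \emph{has exits} if no component of $M\setminus A$ has compact closure. Thus $\varnothing$ has exits if and only if $M$ is open.
\item A \emph{temporal function} for a time-oriented metric is a smooth function whose differential is positive on all future-directed causal vectors. A metric with a temporal function is stably causal.
\item A connected Lorentzian manifold is \emph{$C^2$-inextendible} if it is not isometric to a proper open subset of a connected manifold with a $C^2$ Lorentzian metric. We write $\Kr_g=R_{abcd}R^{abcd}$.
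\item $\delta$ is the euclidean metric on $\R^m$. Minkowski space $\R^{m,1}$ has the orthonormal basis $e_0,e_1,\dots,e_m$, with $e_0$ timelike.
\end{itemize}

\section{Introduction}

\subsection{Statement of the problem}

The first two versions below are the analogues for \eqref{E} of the problems with the same names in \cite{N1}. The third one contains both.

\begin{plainproblem}
Does a given manifold $M$ admit a vacuum metric?
\end{plainproblem}

\begin{homproblem}
Does a given connected component of $\Metr_1(M)$ contain a vacuum metric?
\end{homproblem}

\begin{extproblem}
Let $A$ be a domain in $M$, and let $g_0\in\Metr_1(M)$ be vacuum near $A$. Can $g_0$ be deformed into a vacuum metric without changing it near $A$?
\end{extproblem}

\begin{remarks}[earlier work]\
\begin{enumerate}
\item Every closed manifold $\Sigma$ of dimension $\geq3$ carries vacuum initial data, so $\Sigma\times\R$ has a vacuum metric. Asymptotic flatness does not restrict the spatial topology either; see D.~Witt \cite{Witt} and J.~Isenberg, R.~Mazzeo and D.~Pollack \cite{IMP}. Initial data can be glued locally by the work of J.~Corvino, R.~Schoen, P.~Chru\'sciel, E.~Delay and others \cite{Co,CS,CD,CIP}. These methods yield globally hyperbolic spacetimes, hence product manifolds.
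\item A vacuum metric can be pulled back by a codimension-$0$ immersion. In this way M.~Hirsch's immersion theorem \cite{Hi} settles the plain problem for parallelisable open manifolds. But combining (i) with immersions never produces an orientable $4$-manifold without spin structure, such as $\mathbb{CP}^2\setminus\{\mathrm{point}\}$. R.~Geroch \cite{Ge2} showed that a spacetime can lack a spin structure only if its curvature exceeds a certain threshold, and that many well-known exact solutions do have one.
\item For general topology, \cite{N1} prescribes the scalar curvature, and \cite{N2} constructs metrics which satisfy the dominant energy condition. I know of no earlier general solution of the three problems above.
\end{enumerate}
\end{remarks}

\subsection{The main idea}

This subsection is informal and is not used later.

We first drop the requirement that $M$ be mapped into vacuum spacetimes by local \emph{diffeomorphisms}. We ask only for continuous local maps, related by isometries, together with an identification of tangent spaces. Such a \emph{vacuum atlas} is a structure in the sense of A.~Haefliger \cite{Ha}. On an open manifold, M.~Gromov's h-principle \cite{Gr1} turns it into a vacuum metric. An atlas can be built cell by cell, and an open $n$-manifold needs cells only up to dimension $m=n-1$. So everything comes down to extending an atlas from a sphere $S^{k-1}$ to the disc $D^k$, for $k\leq m$. This reduction is Haefliger's. P.~Landweber \cite{La} used it for complex structures on open manifolds.

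Since $k\leq m$, a second application of Gromov's theorem moves the sphere into a spacelike hypersurface. We then have vacuum initial data near $S^{k-1}\subset\R^m$. In general they do not extend over the disc; the positive mass theorem is an obstacle. But the filling need not be one spacelike disc. It may fold back and forth many times, with different data on different sheets.

We connect the given data, by a path of vacuum data near the sphere, to data which do extend. Two close members of the path can be glued across a collar, provided there are no infinitesimal symmetries. Each gluing gives one sheet of the folded disc. This use of many small steps is modelled on Gromov's treatment of microflexible sheaves \cite{Gr2}. To exclude symmetries, we first drag one point of the sphere into a fixed asymmetric solution. That is possible because any two vacuum germs can be joined along a curve.

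\subsection{Summary of the results}

\begin{theorem}[extension]\label{main}
Let $M$ be a manifold of dimension $n\geq4$, let $\Lambda\in\R$, and let $A\subseteq M$ be a domain with exits. Let $g_0\in\Metr_1(M)$ be vacuum near $A$. Then there is a path in $\Metr_1(M)$, constant near $A$, from $g_0$ to a vacuum metric $g$.

If moreover $g_0$ is time-oriented and $t_0$ is a temporal function for $g_0$ defined near $A$, then $g$ can be chosen to have a temporal function which equals $t_0$ near $A$.
\end{theorem}

Nothing is assumed about the symmetries of $g_0$ near $A$, or about the causal character of $\partial A$. The Riemannian analogue of the theorem is false: Riemannian Einstein metrics are real-analytic \cite{DK}, so a connected one cannot contain both a flat and a nonflat ball.

\begin{theorem}[inextendibility]\label{inext}
If in Theorem \ref{main} the manifold $M$ is connected and $A$ is compact, then in both statements $(M,g)$ can in addition be chosen $C^2$-inextendible.
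\end{theorem}

\begin{corollary}[open manifolds]\label{copen}
Let $M$ be a noncompact connected manifold of dimension $\geq4$, and let $\Lambda\in\R$. Every connected component of $\Metr_1(M)$ contains a $C^2$-inextendible vacuum metric, which can be chosen stably causal if the component is time-orientable. In particular, $M$ admits a $C^2$-inextendible stably causal vacuum metric.
\end{corollary}

For example, $\mathbb{CP}^2\setminus\{\mathrm{point}\}$ is an oriented, stably causal, Ricci-flat spacetime without spin structure.

\begin{corollary}[compact manifolds]\label{ccompact}
Let $M$ be a compact connected manifold of dimension $\geq4$, possibly with boundary. Let $\Lambda\in\R$, and let $\mathscr C$ be a connected component of $\Metr_1(M)$. If $\partial M\neq\varnothing$, then $\mathscr C$ contains a vacuum metric. If $\partial M=\varnothing$, then $\mathscr C$ contains a metric which is vacuum outside any prescribed open ball.
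\end{corollary}

\begin{corollary}[topology change]\label{cchange}
Let $W$ be a compact connected manifold of dimension $\geq4$ with boundary $S_0\sqcup S_1$, let $x$ be an interior point, and let vacuum initial data with cosmological constant $\Lambda$ be given on $S_0$ and $S_1$. Then $W\setminus\{x\}$ has a stably causal vacuum metric for which $S_0$ is a spacelike past boundary, $S_1$ is a spacelike future boundary, and the induced data are the given ones.
\end{corollary}

The point $x$ has to be removed, because a compact stably causal cobordism with spacelike boundary is a product \cite{Ge1}.

\subsection{Overview of the further sections}

Section \ref{atlases} introduces vacuum atlases. Section \ref{constraints} contains the analysis of the constraint equations. Section \ref{filling} shows that spheres can be filled, which is the central step. Section \ref{solutions} proves the results above, and Section \ref{three} gives a counterexample in dimension $3$.

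Besides standard elliptic theory and elementary obstruction theory, we use three theorems without proof. They are stated in Appendix \ref{app}: Gromov's h-principle for open invariant relations, the local solution of the Cauchy problem for \eqref{E}, and the localised deformation theorem for the constraint map.

\section{Vacuum atlases}\label{atlases}

A \emph{Lorentzian bundle} over a topological space $X$ is a rank-$n$ vector bundle with a continuous fibre metric of index $1$. A \emph{bundle isometry} is a continuous map between Lorentzian bundles which covers some map of the base spaces and is a linear isometry on each fibre.

\begin{definition}
Let $E\to X$ be a Lorentzian bundle. A \emph{chart} for $E$ is a bundle isometry $\theta\colon E|U\to TO$, where $U\subseteq X$ is open and $O$ is an $n$-manifold with a vacuum metric. Two charts $\theta,\theta'$ are \emph{compatible} if each point of $U\cap U'$ has a neighbourhood over which $\theta'=T\gamma\circ\theta$, for some isometry $\gamma$ between open subsets of $O$ and $O'$. A \emph{(vacuum) atlas} for $E$ is a family of pairwise compatible charts whose domains cover $X$. We identify two atlases if their union is an atlas.

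Atlases can be pulled back by bundle isometries, and in particular restricted to arbitrary subspaces. A \emph{framed atlas on $X$} is an atlas for $X\times\R^{m,1}$. Two framed atlases on $X$ are \emph{homotopic} if they are the restrictions to the two ends of a framed atlas on $X\times[0,1]$.
\end{definition}

No cocycle condition is needed, because the germ of an isometry at a point is determined by its differential there. For the same reason, atlases can be pasted like continuous maps.

\begin{lemma}[pasting]\label{paste}
Let $(X_i)$ be a locally finite closed cover of $X$. Atlases for the bundles $E|X_i$ which agree on all intersections $X_i\cap X_j$ are the restrictions of a unique atlas for $E$.
\end{lemma}
\begin{proof}
Let $\theta,\theta'$ be charts near $x$ whose restrictions to each $X_i$ are compatible. For each of the finitely many $i$ with $x\in X_i$ we get an isometry $\gamma_i$. All $\gamma_i$ have the differential $\theta'_x\circ\theta_x^{-1}$ at the same point, hence the same germ. So $\theta$ and $\theta'$ are compatible near $x$. This proves uniqueness.

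Existence is therefore a local question, and by induction it suffices to treat two sets $X_1,X_2$ near a point $x\in X_1\cap X_2$. Choose charts $\theta_1,\theta_2$ at $x$ and an isometry $\gamma$ with $\theta_2=T\gamma\circ\theta_1$ near $x$ in $X_1\cap X_2$. The map given by $T\gamma\circ\theta_1$ over $X_1$ and by $\theta_2$ over $X_2$ is continuous near $x$. It is the required chart.
\end{proof}

Thus homotopy of framed atlases is an equivalence relation. Whether a framed atlas on $S^{k-1}$ extends over $D^k$ depends only on its homotopy class.

The next lemma is Haefliger's graph construction \cite{Ha}.

\begin{lemma}[the graph of an atlas]\label{graph}
Let $\At$ be an atlas for a Lorentzian bundle $E$ over a manifold $N$. There are a smooth manifold $Y$ and a continuous map $\sigma\colon N\to Y$ with the following properties.
\begin{enumerate}
\item $Y$ is covered by open sets, each identified with an open subset of $U\times O$ for some chart $\theta\colon E|U\to TO$ of $\At$. The transition maps have locally the form $\id\times\gamma$ with an isometry $\gamma$.
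\item Under these identifications $\sigma(x)=(x,f(x))$, where $f$ is the base map of $\theta$. Along $\sigma$, the isometries in {\rm(i)} are those which relate the charts of $\At$.
\end{enumerate}
\end{lemma}
\begin{proof}
Choose charts $\theta_i\colon E|U_i\to TO_i$ such that $(U_i)$ is a locally finite cover, and an open cover $(V_i)$ with $\overline V_i\subseteq U_i$. For $v\in E_x$ put $\varphi_i(v)=(x,\exp(\theta_iv))$. This is a homeomorphism from a neighbourhood of the zero section in $E|U_i$ onto an open subset of $U_i\times O_i$.

Isometries commute with exponential maps. Hence each zero vector $0_x$ has an open neighbourhood $Y_x\subseteq E$ with this property: for all $i$ such that $V_i$ meets the projection of $Y_x$, the map $\varphi_i$ is an open embedding on $Y_x$, and any two of these maps differ by some $\id\times\gamma$. Let $Y=\bigcup_xY_x$, with the smooth structure given by the maps $\varphi_i$ on the sets $Y_x\cap E|V_i$. As an open subset of $E$, it is Hausdorff and second countable. Let $\sigma$ be the zero section.
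\end{proof}

\begin{remark}\label{graphrem}
By (i), $TY$ splits as $\mathcal H\oplus\mathcal V$, where $\mathcal H$ is tangent to the factors $U$ and $\mathcal V$ to the factors $O$. The tensor fields $\pr_O^*g_O$ fit together to a field $G$ on $Y$, which has kernel $\mathcal H$ and makes $\mathcal V$ a Lorentzian bundle. The maps $T\pr_O$ form an atlas $\At_Y$ for $\mathcal V$. By (ii), the charts of $\At$ fit together to a bundle isometry $\Theta\colon E\to\mathcal V$ over $\sigma$, and $\Theta^*\At_Y=\At$.
\end{remark}

\section{The constraint equations}\label{constraints}

\subsection{Data and their atlases}

By \emph{data} on an $m$-manifold we mean a pair $\dat=(h,K)$ of a Riemannian metric and a symmetric $2$-tensor field. The \emph{constraint map} is
\[
\Phi(h,K)=\big(\scal_h+(\tr_hK)^2-|K|_h^2,\;\divergence_hK-d\tr_hK\big).
\]
The data are \emph{vacuum} if $\Phi(\dat)=(2\Lambda,0)$.

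\begin{definition}
Let $\dat=(h,K)$ be vacuum data on an open set $N\subseteq\R^m$, and let $N\hookrightarrow O$ be a development (Theorem \ref{cauchy}). Send $e_1,\dots,e_m$ to the Gram--Schmidt orthonormalisation of the coordinate vector fields, and $e_0$ to the unit normal which defines $K$. This is a chart for $N\times\R^{m,1}$. We denote the framed atlas that it defines by $\At(\dat)$.
\end{definition}

By local uniqueness, $\At(\dat)$ does not depend on the development. Its restriction to an open subset depends only on the restriction of $\dat$.

\begin{remark}\label{point}
Every framed atlas on a point has the form $\At(\dat)|\{0\}$, with vacuum data $\dat=(h,K)$ near $0$ such that $h(0)=\delta$. Namely, if $\theta$ is a chart, take the data induced by $x\mapsto\exp(\sum_ix_i\theta e_i)$ and by the unit normal which is $\theta e_0$ at $0$.
\end{remark}

\subsection{An elliptic lemma}

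For a compact set $Z\subset\R^m$ and $r>0$, let $\psi_r\colon\R^m\to[0,1]$ be a smooth function which is $1$ within distance $r$ of $Z$ and $0$ beyond distance $2r$.

\begin{lemma}\label{elliptic}
Let $Z\subset\R^m$ be compact with measure zero. For $s\in[0,1]$ let
\[
P_s(w)=a_s^{ij}(x)\,\partial_i\partial_jw+F_s(x,w,\partial w)
\]
act on $\R^l$-valued functions near $Z$, where $a$ and $F$ are smooth in all variables and $(a_s^{ij})$ is positive definite. Then there is an open neighbourhood $\Omega_0$ of $Z$ and, for all small $r$, there are functions $w_{r,s}\in C^\infty(\Omega_0,\R^l)$ such that
\begin{enumerate}
\item $P_s(w_{r,s})=(1-\psi_r)P_s(0)$;
\item $s\mapsto w_{r,s}$ is continuous into $C^\infty_{\rm loc}(\Omega_0)$, and $w_{r,s}=0$ whenever $P_s(0)\equiv0$;
\item if all $P_s(0)$ vanish on an open set $B'\subseteq\Omega_0$, then $w_{r,s}\to0$ in $C^\infty_{\rm loc}(B')$ as $r\to0$, uniformly in $s$.
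\end{enumerate}
\end{lemma}
\begin{proof}
Let $L_s$ be the linearisation of $P_s$ at $0$. Let $\Omega_0$ be a smoothly bounded neighbourhood of $Z$ inside a fixed compact neighbourhood. For $w$ vanishing on $\partial\Omega_0$ we have
\[
-\int\langle L_sw,w\rangle\geq c\|\partial w\|_{L^2}^2-C\|w\|_{L^2}^2,
\qquad
\|w\|_{L^2}\leq C|\Omega_0|^{1/m}\|\partial w\|_{L^2},
\]
with positive constants independent of $s$ and $\Omega_0$. Fix $\Omega_0$ with such small measure that these inequalities make every $L_s$ injective.

Fix $q>m$. As a map $W^{2,q}\cap W_0^{1,q}\to L^q$, the operator $L_s$ is a compact perturbation of the isomorphism $a_s^{ij}\partial_i\partial_j$ (see \cite[Theorem 9.15]{GT}). So it is an isomorphism. Since $W^{2,q}\subset C^1$, the map $(s,w)\mapsto P_s(w)$ is continuously differentiable between these spaces. By the implicit function theorem and the compactness of $[0,1]$, the equation $P_s(w)=P_s(0)+f$ has a unique small solution for every sufficiently small $f\in L^q$. It depends continuously on $(s,f)$ and satisfies $\|w\|_{W^{2,q}}\leq C\|f\|_{L^q}$.

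Take $f=-\psi_rP_s(0)$. As $Z$ has measure zero, $f\to0$ in $L^q$ for $r\to0$, uniformly in $s$. This gives (i). Interior elliptic regularity shows that $w_{r,s}$ is smooth, with local bounds for all derivatives which are uniform in $s$ for fixed $r$. On $B'$ the equation reads $P_s(w_{r,s})=0$, so there the bounds are uniform in $r$ too. Together with the continuity and convergence in $C^1$, these bounds imply (ii) and (iii).
\end{proof}

\subsection{Data without symmetries}

A \emph{KID} (Killing initial datum) of $\dat=(h,K)$ on an open set is a pair $(\alpha,\xi)$ of a function and a vector field in the kernel of the formal adjoint of the linearisation $D_\dat\Phi$. No boundary condition is imposed, and $\dat$ need not be vacuum. The following facts are standard; see \cite{CD,BCS}.

\begin{facts}\label{kid}\
\begin{enumerate}
\item Every KID satisfies $\Lie_\xi h=-4\alpha K$.
\item A KID on a connected open set which vanishes on a nonempty open subset is zero.
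\item If $\dat_i\to\dat$ in $C^\infty_{\rm loc}$ on a connected open set and every $\dat_i$ has a nonzero KID there, then so has $\dat$.
\end{enumerate}
\end{facts}
\begin{proof}
Variation of $K$ gives the adjoint equation $(\tr_hb)h-b=0$ for $b=\frac12\Lie_\xi h+2\alpha K$. Hence $b=0$, which is (i). Differentiating (i) and permuting the indices expresses $\nabla^2\xi$ linearly in the $1$-jet of $(\alpha,\xi)$. Variation of $h$ expresses $\nabla^2\alpha-(\Delta\alpha)h$, and thus $\nabla^2\alpha$, linearly in this $1$-jet. So the $1$-jet solves a linear ordinary differential equation along every curve, with coefficients depending continuously on the $2$-jet of $\dat$. This gives (ii). For (iii), normalise the $1$-jets at one point and apply the Arzel\`a--Ascoli theorem.
\end{proof}

R.~Beig, Chru\'sciel and Schoen \cite{BCS} proved that local KIDs and local conformal Killing fields are nongeneric. We need only one example in each dimension, and we give a direct construction.

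\begin{lemma}\label{asym}
There are vacuum data $\dat_*=(h_*,K_*)$ near $0\in\R^m$, with $h_*(0)=\delta$, which have no nonzero KID on any connected open neighbourhood of $0$.
\end{lemma}
\begin{proof}
Choose a finite set $V\subset\{1<|v|<2\}$ on which no nonzero polynomial of degree $\leq2$ vanishes identically. For large $j$ and $v\in V$, the balls $B_{j,v}$ with centre $2^{-j}v$ and radius $8^{-j}$ are disjoint. In a compact subset of each ball, perturb $\delta$ to a metric which is not locally conformally flat; this is possible as $m\geq3$. Take the perturbations so small that the resulting metric $\hat h$ is smooth at $0$. Let $F_{j,v}\subset B_{j,v}$ be the support, in this ball, of the Weyl tensor (of the Cotton tensor if $m=3$). It is compact and nonempty.

Let $\xi$ be a conformal Killing field of $\hat h$ on a connected neighbourhood of $0$. For large $j$, its local flow preserves $F_{j,v}$. Put $z=2^{-j}v$, and let $x$ maximise the euclidean scalar product $\langle\xi(z),\cdot\rangle$ on $F_{j,v}$. Then $\langle\xi(z),\xi(x)\rangle=0$, so
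\[
|\xi(z)|\leq|\xi(z)-\xi(x)|=O(8^{-j}).
\]
The second-order Taylor polynomial $T$ of $\xi$ at $0$ therefore satisfies $T(2^{-j}v)=O(8^{-j})$ for all $v\in V$. By the choice of $V$, the coefficients of $T(2^{-j}\,\cdot)$ are $O(8^{-j})$. Hence $T=0$. In dimension $\geq3$ a conformal Killing field is determined by its $2$-jet at one point, so $\xi=0$.

For $h_*=e^{2u}\hat h$ we have
\begin{equation}\label{conf}
e^{2u}\scal_{h_*}=\scal_{\hat h}-2(m-1)\Delta_{\hat h}u-(m-1)(m-2)|du|_{\hat h}^2 .
\end{equation}
By Lemma \ref{elliptic} with $Z=\{0\}$, we can thus choose $u$ such that $\scal_{h_*}=2\Lambda-m(m-1)$ near $0$. Then $\dat_*=(h_*,h_*)$ is vacuum near $0$. For a KID of $\dat_*$, Fact \ref{kid}(i) says that $\xi$ is a conformal Killing field. So $\xi=0$, and then $\alpha=0$. A linear change of coordinates arranges $h_*(0)=\delta$.
\end{proof}

\subsection{Joining two germs}

For data $\dat=(h,K)$ near $0$ and $\eps>0$, let $\dat^\eps$ have the components $h_{ij}(\eps x)$ and $\eps K_{ij}(\eps x)$. This corresponds to multiplying the spacetime metric by $\eps^{-2}$. So $\dat$ is vacuum if and only if $\Phi(\dat^\eps)=(2\eps^2\Lambda,0)$. If $h(0)=\delta$, then $\dat^\eps\to(\delta,0)$ in $C^\infty_{\rm loc}(\R^m)$ as $\eps\to0$.

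Let $Q$ be the closed ball with centre $3e_2$ and radius $\frac12$. We glue two arbitrary germs at a small scale, at the price of violating the constraints in $Q$.

\begin{lemma}\label{join}
Let $\dat_-,\dat_+$ be vacuum data near $0$ whose metrics equal $\delta$ at $0$, and let $j\in\N$. For all small $\eps$ there are data $\mathfrak D_\eps$ on $\{|x|<5\}\setminus Q$ such that
\[
\Phi(\mathfrak D_\eps)=(2\eps^2\Lambda,0),\qquad
\mathfrak D_\eps=\dat_-^\eps\ \text{ for }|x|\leq1,\qquad
\mathfrak D_\eps=\dat_+^\eps\ \text{ for }|x|\geq4,
\]
and $\mathfrak D_\eps\to(\delta,0)$ in $C^j$ as $\eps\to0$.
\end{lemma}
\begin{proof}
Let $\Omega=\{1<|x|<4\}$. Choose a pair $\mu$ of symmetric tensor fields, supported in the interior of $Q$, such that $(\delta,0)+\mu$ are data which equal a translate of $\dat_*$ near $3e_2$. By Lemma \ref{asym} and Fact \ref{kid}(ii), these data have no nonzero KID on $\Omega$.

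Let $\chi$ be a cutoff function which is $0$ for $|x|\leq\frac32$ and $1$ for $|x|\geq2$. Put
\[
\mathfrak c_\eps=(1-\chi)\dat_-^\eps+\chi\dat_+^\eps,\qquad
f_\eps=(2\eps^2\Lambda,0)-\Phi(\mathfrak c_\eps).
\]
Then $f_\eps$ is supported in $\{\frac32\leq|x|\leq2\}$. As $\eps\to0$, we have $f_\eps\to0$ and $\mathfrak c_\eps+\mu\to(\delta,0)+\mu$ smoothly. Theorem \ref{deform} yields smooth $\beta_\eps$, vanishing outside $\Omega$ and tending to $0$ in $C^j$, with
\[
\Phi(\mathfrak c_\eps+\mu+\beta_\eps)=\Phi(\mathfrak c_\eps+\mu)+f_\eps .
\]
Outside $Q$ we have $\mu=0$, so $\mathfrak D_\eps=\mathfrak c_\eps+\beta_\eps$ has the required properties.
\end{proof}

\begin{corollary}\label{connected}
Any two framed atlases on a point are homotopic.
\end{corollary}
\begin{proof}
Write them as $\At(\dat_\pm)|\{0\}$, by Remark \ref{point}. Apply Lemma \ref{join} and undo the scaling. We get vacuum data $\mathfrak D$ near the segment from $0$ to $x_0=\frac92\eps e_1$, which equal $\dat_-$ near $0$ and $\dat_+$ near $x_0$. Follow $\At(\mathfrak D)$ along the segment from $0$ to $x_0$, and then $\At(\dat_+)$ back to $0$.
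\end{proof}

\section{Filling spheres}\label{filling}

\emph{Throughout the first three subsections, $2\leq k\leq m$. We write $S$ for the unit sphere in $\R^k\subseteq\R^m$, fix $p\in S$, and translate $\dat_*$ so that it is centred at $p$.}

We identify a tubular neighbourhood $N\subset\R^m$ of $S$ with the set of all $(y,v)\in S\times\R^{m-k+1}$ with $|v|<\frac12$, in such a way that $|v|$ is the distance to $S$. Note that $S$ is connected, and that $N$ is a connected open $m$-manifold.

\subsection{Making the sphere spacelike}

\begin{lemma}\label{spacelike}
Every framed atlas $\At$ on $S$ is homotopic to $\At(\dat_0)|S$, for some vacuum data $\dat_0$ on $N$ which equal $\dat_*$ near $p$.
\end{lemma}
\begin{proof}
By Corollary \ref{connected} and Lemma \ref{paste}, $\At$ extends to a framed atlas on $(S\times\{0\})\cup(\{p\}\times[0,1])$ whose restriction to $(p,1)$ is $\At(\dat_*)|\{p\}$. This space is a retract of $S\times[0,1]$. After a homotopy we may thus assume $\At|\{p\}=\At(\dat_*)|\{p\}$. Pull $\At$ back by the projection $N\to S$, and form $Y,G,\mathcal V,\Theta$ as in Lemma \ref{graph} and Remark \ref{graphrem}.

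Consider the condition on maps $\phi\colon N\to Y$ that $\phi^*G$ be positive definite. It is an open invariant relation. The restriction of $\Theta$ to $N\times\R^m=TN$ is a formal solution.

Near $\sigma(p)$, identify $Y$ with an open subset of $U\times O$ by means of a chart $\theta$. By our assumption at $p$, there is a spacelike embedding $\iota_*$ of a neighbourhood of $p$ into $O$ which induces $\dat_*$ and whose frame at $p$ is $\theta_p$. As $h_*(p)=\delta$, the local solution $x\mapsto(p,\iota_*(x))$ has the same $1$-jet at $p$ as the formal solution. The relation is open. So we can deform the formal solution, keeping it fixed at $p$, until it agrees with this local solution near a small closed ball around $p$. The ball has exits in $N$. Theorem \ref{gromov} then gives a further homotopy of formal solutions, fixed near $p$, which ends in a solution $\phi$.

Let $\Theta_t\colon N\times\R^m\to TY$, $t\in[0,1]$, be the whole homotopy. Project the vectors $\Theta_te_1,\dots,\Theta_te_m$ to $\mathcal V$ and orthonormalise them by Gram--Schmidt. Complete them by the unit normal in $\mathcal V$ which depends continuously on $t$ and is $\Theta e_0$ for $t=0$. Pulling back $\At_Y$, we obtain a homotopy of framed atlases on $N$ which starts at $\At$.

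For $t=1$, the local maps $\pr_O\circ\phi$ are spacelike immersions with unit normals, and they differ by isometries. So they induce well-defined vacuum data $\dat_0$ on $N$, equal to $\dat_*$ near $p$. By local uniqueness, the final atlas is $\At(\dat_0)$.
\end{proof}

\subsection{A path of vacuum data}

\begin{lemma}\label{path}
Let $\dat_0,\dat_1$ be vacuum data on $N$ which equal $\dat_*$ near $p$. There are a smooth function $\rho\colon S\to(0,\frac18)$ and vacuum data $\tilde\dat_s$, $s\in[0,1]$, on a fixed neighbourhood of the tube $\{|v|\leq4\rho(y)\}$, such that
\begin{enumerate}
\item $s\mapsto\tilde\dat_s$ is continuous into $C^\infty_{\rm loc}$, with $\tilde\dat_0=\dat_0$ and $\tilde\dat_1=\dat_1$;
\item no $\tilde\dat_s$ has a nonzero KID on $\Omega=\{|v|<3\rho(y)\}$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $(h,K)=(h_s,K_s)=(1-s)\dat_0+s\dat_1$. For a pair $w=(u,X)$ of a function and a $1$-form put
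\[
\dat_s[w]=\big(e^{2u}h,\;e^{2u}(K+\mathcal DX)\big),\qquad
\mathcal DX=\Lie_{X^\sharp}h-\tfrac1{m-1}(\divergence_hX)\,h .
\]
We have $\tr_h\mathcal DX=\frac{m-2}{m-1}\divergence_hX$ and
\[
\divergence_h\mathcal DX=\nabla^i\nabla_iX+\Ric_h(X^\sharp,\cdot)+\tfrac{m-2}{m-1}\,d\divergence_hX .
\]
So the only second derivatives of $w$ in the second component $\Phi_2(\dat_s[w])$ occur in the term $\nabla^i\nabla_iX$. By the formula \eqref{conf}, the only ones in $e^{2u}\Phi_1(\dat_s[w])$ occur in $-2(m-1)\Delta_hu$. Hence
\[
P_s(w)=\Big(-\frac{e^{2u}}{2(m-1)}\big(\Phi_1(\dat_s[w])-2\Lambda\big),\;\Phi_2(\dat_s[w])\Big)
\]
has the form required in Lemma \ref{elliptic}, with $a_s^{ij}=h_s^{ij}$. We apply that lemma with $Z=S$ and put $\tilde\dat_s=\dat_s[w_{r,s}]$. Since $P_0(0)$ and $P_1(0)$ vanish identically, (i) holds.

Choose open discs $U\Subset U'\subset S$ around $p$ and $a\in(0,\frac1{10})$ such that $B'=U'\times\{|v|<5a\}$ lies in $\Omega_0$ and $\dat_0=\dat_1=\dat_*$ on $B'$. All $P_s(0)$ vanish on $B'$. So $\tilde\dat_s$ is vacuum on $B'\cup\{|v|<r\}$. As $r\to0$, it converges to $\dat_*$ in $C^\infty_{\rm loc}(B')$, uniformly in $s$. By Lemma \ref{asym} and Fact \ref{kid}(iii), we can fix $r$ so small that no $\tilde\dat_s$ has a nonzero KID on $B=U\times\{|v|<a\}$.

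Finally choose $\rho\leq a$ with $\rho=a$ on $U$ and $4\rho<r$ outside $U'$. Then the tube lies in $B'\cup\{|v|<r\}$. The set $\Omega$ is connected and contains $B$, so (ii) follows from Fact \ref{kid}(ii).
\end{proof}

\subsection{Folding}

A path of vacuum data is not yet a homotopy of atlases, because the geometry changes along it. The following lemma replaces it by finitely many gluings.

\begin{lemma}\label{fold}
In the situation of Lemma \ref{path}, the framed atlases $\At(\dat_0)|S$ and $\At(\dat_1)|S$ are homotopic.
\end{lemma}
\begin{proof}
It suffices to show that the homotopy class of $\At(\tilde\dat_s)|S$ is locally constant in $s$. We use the coordinate $z=v/\rho(y)$. For $|t|\leq4$ let $i_t\colon S\to N$ be the embedding given by $z=(t,0,\dots,0)$. Let $\chi$ be a cutoff function which is $0$ for $z_1\leq-1$ and $1$ for $z_1\geq1$. Let $\psi$ be a cutoff function which is $1$ for $|z|\leq2$ and has compact support in $\Omega=\{|z|<3\}$.

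Fix $s$. For $s'\in[0,1]$ put
\[
\mathfrak c=(1-\chi)\tilde\dat_s+\chi\tilde\dat_{s'},\qquad
\mathfrak e=\Phi(\mathfrak c)-(2\Lambda,0).
\]
The error $\mathfrak e$ vanishes for $|z_1|\geq1$. As $s'\to s$, we have $\mathfrak c\to\tilde\dat_s$ and $\mathfrak e\to0$ smoothly on $\overline\Omega$. For $s'$ close to $s$, Theorem \ref{deform} thus gives a smooth $\beta$, vanishing outside $\Omega$, such that $\mathfrak D=\mathfrak c+\beta$ satisfies
\[
\Phi(\mathfrak D)-(2\Lambda,0)=(1-\psi)\,\mathfrak e .
\]
The right-hand side vanishes near $i_t(S)$ for all $t\in[-4,4]$. For $|t|<2$ this is because $\psi=1$ there, and for $|t|>1$ because $\mathfrak e=0$ there. So $\At(\mathfrak D)$ is defined near the cylinder $\bigcup_ti_t(S)$. Moreover, $\mathfrak D=\tilde\dat_s$ near $i_{-4}(S)$, and $\mathfrak D=\tilde\dat_{s'}$ near $i_4(S)$. Varying $t$, we get homotopies
\[
i_0^*\At(\tilde\dat_s)\simeq i_{-4}^*\At(\tilde\dat_s)=i_{-4}^*\At(\mathfrak D)\simeq i_4^*\At(\mathfrak D)=i_4^*\At(\tilde\dat_{s'})\simeq i_0^*\At(\tilde\dat_{s'}).\qedhere
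\]
\end{proof}

\subsection{Summary of the results obtained so far}

\begin{proposition}\label{fill}
For $0\leq k\leq m$, every framed atlas on $S^{k-1}$ extends to a framed atlas on $D^k$.
\end{proposition}
\begin{proof}
For $k=0$ this says that some vacuum metric exists; take one of constant curvature. The case $k=1$ is Corollary \ref{connected}.

Let $k\geq2$. By Lemma \ref{spacelike}, we may assume that the atlas is $\At(\dat_0)|S$, with $\dat_0=\dat_*$ near $p$. Choose a diffeomorphism $\iota$ from $\R^m$ onto a small ball around $p$ in $N$ which is the identity near $p$. Then $\dat_1=\iota^*\dat_0$ are vacuum data on all of $\R^m$, and they equal $\dat_*$ near $p$. By Lemma \ref{fold}, our atlas is homotopic to $\At(\dat_1)|S$. The latter is the restriction of $\At(\dat_1)|D^k$.
\end{proof}

\section{Solutions on manifolds of dimension $\geq4$}\label{solutions}

\subsection{The extension theorem}

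\begin{proof}[\textsc{Proof of Theorem \ref{main}}]
By adding a thin collar to $A$, we obtain a domain $A'$ with exits which contains $A$ in its interior, and near which $g_0$ is vacuum. Let $E$ be the Lorentzian bundle $(TM,g_0)$. Over $A'$ it has a tautological atlas, whose only chart is the inclusion into the tangent bundle of a vacuum neighbourhood of $A'$.

\emph{First step: an atlas for $E$.} Triangulate $M$ with $A'$ as a subcomplex. Let $P$ be the union of $A'$ and the $m$-skeleton. Over each simplex, $E$ is isometric to the trivial bundle with fibre $\R^{m,1}$. By Proposition \ref{fill}, Lemma \ref{paste} and induction over the skeleta, the tautological atlas extends to an atlas for $E|P$.

The identity of $M$ is homotopic relative to $A'$ to a map $R\colon M\to P$. Indeed, the obstructions lie in the groups $H^j(M,A';\pi_j(M,P))$, and $\pi_j(M,P)$ is trivial for $j<n$. By Poincar\'e--Lefschetz duality, $H^n(M,A')$ with any local coefficients is a locally finite homology group of degree $0$ of $M\setminus\operatorname{int}A'$. It vanishes because all components of this manifold are noncompact.

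The homotopy provides a bundle isometry $E\to E|P$ over $R$ which is the identity over $A'$. Pulling back, we get an atlas for $E$ which is tautological over $A'$.

\emph{Second step: a metric.} Form $Y,\sigma,G,\mathcal H,\Theta$ for this atlas. Over the interior of $A'$, the map $\sigma$ is locally $x\mapsto(x,x)$, up to an isometry in the second factor. Let $\lambda$ be a function on $M$ which is $1$ near $A$ and supported in the interior of $A'$. Using $\mathcal H_{\sigma(x)}=T_xM$, define
\[
\Psi\colon TM\to TY=\mathcal H\oplus\mathcal V,\qquad \Psi(v)=(\lambda v,\Theta v).
\]
Then $\Psi^*G=g_0$, and $\Psi=T\sigma$ near $A$.

The condition on maps $\phi\colon M\to Y$ that $\phi^*G$ be nondegenerate is an open invariant relation. The map $\Psi$ is a formal solution, holonomic near $A$. Theorem \ref{gromov} gives a homotopy $\Psi_t$ of formal solutions, constant near $A$, from $\Psi$ to the differential of a solution $\phi$. The local maps $\pr_O\circ\phi$ are local diffeomorphisms, so $g=\phi^*G$ is a smooth vacuum metric. The forms $\Psi_t^*G$ are a path of continuous Lorentzian metrics from $g_0$ to $g$, constant near $A$. We smooth it, keeping it fixed at the ends and near $A$.

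\emph{The temporal function.} Extend $t_0$ from a neighbourhood of $A$ to a smooth function on $M$. The covectors which are positive on all future-directed $g_0$-causal vectors form convex cones. So there is a $1$-form $\tau$ with values in these cones which equals $dt_0$ near $A$. Now repeat the second step for maps $(\phi,t)\colon M\to Y\times\R$, with the open invariant relation that $\phi^*G$ be nondegenerate and $dt$ be timelike for it. The formal solution consists of $\Psi$, $t_0$ and $\tau$. The resulting function $t$ is temporal for the time orientation which the path carries from $g_0$ to $g$.
\end{proof}

\subsection{Inextendible solutions}

We use the extension theorem infinitely often, in order to put large curvature in the way of escaping geodesics.

\begin{lemma}\label{finger}
Let $c\colon[t_0,t_1]\to M$ be a spacelike geodesic of a vacuum metric, and let $C\in\R$. There are $t_2\in(t_0,t_1)$, a vacuum $n$-manifold $O$ and an embedded geodesic $\tilde c\colon[t_2,t_1]\to O$ with the following properties: $\Kr(\tilde c(t_1))>C$, and some isometry from a neighbourhood of $c(t_2)$ into $O$ maps $c'(t_2)$ to $\tilde c'(t_2)$.
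\end{lemma}
\begin{proof}
We may assume that $c$ has unit speed. Choose an orthonormal frame at $c(t_1)$ whose first spacelike vector is $c'(t_1)$. Let $\dat_+$ be the data from Remark \ref{point}. Their hypersurface contains $c$ as the $x_1$-axis.

The Kottler metric
\[
-V\,dt^2+V^{-1}dr^2+r^2g_{S^{n-2}},\qquad V=1-r^{3-n}-\frac{2\Lambda r^2}{(n-1)(n-2)},
\]
is vacuum, and $\Kr\to\infty$ as $r\to0$. Let $\dat_-$ be data as in Remark \ref{point} at a point $o$ of this spacetime with $\Kr(o)>C$.

Apply Lemma \ref{join} with a large $j$. The segment $I$ from $-\frac92e_1$ to $0$ does not meet $Q$. By Theorem \ref{cauchy}(iii), the developments of $\mathfrak D_\eps$ converge in $C^2$ to the Minkowski metric on a fixed spacetime neighbourhood of $I$. Consider in these developments the geodesic of length $\frac92$ which starts at $-\frac92e_1$ with velocity $e_1$. It converges in $C^1$ to $I$. For small $\eps$ it is therefore embedded, and it ends close to $0$, where the development is that of $\dat_-^\eps$. It starts where the development is that of $\dat_+^\eps$.

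Undo the scaling and put $t_2=t_1-\frac92\eps$. The geodesic then starts like $c$ at $t_2$. Its endpoint corresponds to a point of the Kottler spacetime which tends to $o$ as $\eps\to0$.
\end{proof}

\begin{proof}[\textsc{Proof of Theorem \ref{inext}}]
Every compact subset of $M$ lies in the interior of a compact domain with exits: take any compact domain around it and add the relatively compact components of the complement. Let $(\mathcal O_j)_{j\geq1}$ run through a countable base of the topology of $TM$, with each member occurring infinitely often.

We construct vacuum metrics $g_j$ on $M$ and an exhaustion by compact domains $M_j$ with exits. Let $g_1$ be given by Theorem \ref{main}, and let $A\subset\operatorname{int}M_1$. Suppose that $g_j$ and $M_j$ have been chosen. Call $j$ \emph{active} if there is a spacelike $g_j$-geodesic $c$ with $c(0)\in M_j$, $c'(0)\in\mathcal O_j$, and $c(t)\notin M_j$ for some $t\in(0,1)$. If $j$ is not active, put $g_{j+1}=g_j$ and $A_j=M_j$.

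Let $j$ be active, and choose such a $c$. Add to $M_j$ a collar so thin that $c$ leaves the enlarged domain $M_j'$ before time $1$. By Sard's theorem we may assume that $c$ is transverse to $\partial M_j'$. Let $t_0$ be the first time at which $c$ meets $\partial M_j'$. Choose $t_1\in(t_0,1)$ such that $c$ embeds $[t_0,t_1]$ and maps $(t_0,t_1]$ outside $M_j'$.

Apply Lemma \ref{finger} with $C=j$. By the tubular neighbourhood theorem, the germ of the isometry extends to a diffeomorphism between neighbourhoods of the two arcs which maps $c(t)$ to $\tilde c(t)$ for $t\in[t_2,t_1]$. We use the pulled-back metric near $c([t_2,t_1])$, and $g_j$ near $M_j'\cup c([t_0,t_2])$. This defines a vacuum metric $\tilde g$ near $L=M_j'\cup c([t_0,t_1])$. For this metric, $c|[0,t_1]$ is a geodesic and $\Kr_{\tilde g}(c(t_1))>j$.

The set $L$ has arbitrarily small compact neighbourhoods which are domains isotopic to $M_j'$ and which deformation retract onto $M_j'$. On such a neighbourhood, $\tilde g$ is homotopic to $g_j$ relative to $M_j'$. Let $A_j$ be a smaller one; it has exits. By homotopy extension, there is a Lorentzian metric on $M$ which equals $\tilde g$ near $A_j$ and is homotopic to $g_j$ relative to a neighbourhood of $M_j$. Theorem \ref{main} deforms it into a vacuum metric $g_{j+1}$ which equals $\tilde g$ near $A_j$. In either case, choose $M_{j+1}$ with $A_j$ in its interior, and so large that the $M_j$ exhaust $M$.

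Define $g$ by $g=g_j$ near $M_j$. It is a smooth vacuum metric. The $j$th homotopy is constant on $M_j$, so the concatenation of all of them is a path from $g_1$ to $g$, constant near $A$.

If a temporal function is required, we carry it along. In an active step, extend its differential from a neighbourhood of $M_j'$ along the arc, as a field of covectors which are positive on the future cones of $\tilde g$. Any covector field along an embedded arc is the differential of a function there. So we get a temporal function near $L$, hence near $A_j$ if that is small enough. The second part of Theorem \ref{main} extends it to $M$.

Suppose now that $M$ is a proper open subset of a connected $C^2$ Lorentzian manifold $\hat M$. Any two points of $\hat M$ are joined by a broken spacelike geodesic, because the classes of this equivalence relation are open. So there is a spacelike geodesic $\hat c\colon[0,1]\to\hat M$ with $\hat c(0)\in M$ and $\hat c(t)\notin M$ for some $t<1$. Choose a member $\mathcal O\ni\hat c'(0)$ of our base so small that all $\hat M$-geodesics with initial vector in $\mathcal O$ are defined on $[0,1]$ and map it into one compact set. The continuous function $\Kr$ is bounded on this set.

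Since $g_j=g$ near $M_j$, the geodesic $\hat c$ shows that every large $j$ with $\mathcal O_j=\mathcal O$ is active. For each such $j$, some $g$-geodesic with initial vector in $\mathcal O$ reaches a point with $\Kr_g>j$ before time $1$. This is a contradiction.
\end{proof}

\subsection{The corollaries}

\begin{proof}[\textsc{Proof of Corollary \ref{copen}}]
Apply Theorem \ref{inext} with $A=\varnothing$. A time-orientable component exists because $M$ has a nowhere vanishing vector field.
\end{proof}

\begin{proof}[\textsc{Proof of Corollary \ref{ccompact}}]
Let $g_0\in\mathscr C$. If $\partial M\neq\varnothing$, attach an open collar, extend $g_0$, apply Theorem \ref{main} with $A=\varnothing$, and restrict the path to $M$.

If $M$ is closed, remove a point $x$ of the ball. Theorem \ref{main} gives a smooth path $(g_s)_{s\in[0,1]}$ on $M\setminus\{x\}$ with $g_1$ vacuum. Let $\lambda\colon M\to[0,1]$ be smooth, $0$ near $x$ and $1$ outside the ball. Then $y\mapsto g_{\lambda(y)}(y)$ is the required metric.
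\end{proof}

\begin{proof}[\textsc{Proof of Corollary \ref{cchange}}]
Let $M$ be $W\setminus\{x\}$ with an open collar attached. By Theorem \ref{cauchy}, there is a vacuum metric $-dt^2+h_t$ near a two-sided collar $A=\partial W\times[-\eta,\eta]$ which induces the given data. We arrange that $\partial_t$ points into $W$ along $S_0$ and out of $W$ along $S_1$. The domain $A$ has exits: the outer components of its complement lead to the open ends of the collar, and the inner one to $x$.

The field $\partial_t$ extends to a nowhere vanishing vector field on $M$, since all zeroes can be moved to $x$. Extend $dt^2+h_t$ to a Riemannian metric, and reverse its sign along this vector field. The result is a time-oriented Lorentzian metric $g_0$ which equals $-dt^2+h_t$ near $A$. Apply Theorem \ref{main} with $t_0=t$, and restrict to $W\setminus\{x\}$.
\end{proof}

\section{The three-dimensional case}\label{three}

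For $n=3$, vacuum metrics have constant curvature. So there are no vacuum data without local symmetries, and Lemma \ref{asym} fails. Theorem \ref{main} fails too, already for $A=\varnothing$.

\begin{proposition}
Let $\Lambda\leq0$. The component of $\Metr_1(S^2\times\R)$ which contains $g_{S^2}-dt^2$ contains no vacuum metric.
\end{proposition}
\begin{proof}
For every metric in this component, the maximal spacelike subbundles are isomorphic to the pullback of $TS^2$ (see \cite[Appendix C]{N1}), which is nontrivial. Since $S^2\times\R$ is simply connected, a vacuum metric would admit a local isometry into Minkowski space or into the universal cover of anti-de Sitter space. Both are contractible. So the metric would have a trivial maximal spacelike subbundle.
\end{proof}

\appendix
\section{Topological and analytic background}\label{app}

A subset $\mathscr R\subseteq J^1(N,Y)$ is \emph{invariant} if it is preserved under composition with local diffeomorphisms of $N$. A \emph{formal solution} is a continuous section of $\mathscr R\to N$. It is \emph{holonomic} where it is the $1$-jet of a smooth map.

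\begin{theorem}[Gromov \cite{Gr1}; see {\cite[Theorem 7.2.4]{EM}}]\label{gromov}
Let $N,Y$ be manifolds, let $\mathscr R\subseteq J^1(N,Y)$ be open and invariant, and let $B\subseteq N$ be a domain with exits. Every formal solution which is holonomic near $B$ is homotopic to a holonomic one, through formal solutions which are constant near $B$.
\end{theorem}

\begin{theorem}[the Cauchy problem; see \cite{CBG,Ri}]\label{cauchy}\
\begin{enumerate}
\item All vacuum data $(h,K)$ on an $m$-manifold $N$ have a \emph{development}: a spacelike embedding, with a unit normal, into a vacuum $n$-manifold, whose first and second fundamental forms are $h$ and $K$. Conversely, such embeddings induce vacuum data.
\item Two developments of the same data are related near $N$ by an isometry which respects the embeddings and the normals.
\item There is $j=j(n)$ with the following property. Let $\dat_i$ be vacuum data on an open set $N\subseteq\R^m$, for cosmological constants $\Lambda_i\to0$, and let $\dat_i\to(\delta,0)$ in $C^j$. Let $I\subset N$ be compact. Then for large $i$ the developments exist, in Gaussian coordinates, on a fixed neighbourhood of $I\times\{0\}$ in $\R^m\times\R$. There they are uniquely determined by $\dat_i$, and they converge in $C^2$ to the Minkowski metric.
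\end{enumerate}
\end{theorem}

The last theorem extends Corvino's theorem on scalar curvature \cite{Co}. We need the version with smooth solutions which is locally uniform in the background data. See \cite[Theorem 2]{CS} and, for all dimensions, \cite[Section 5]{CD}.

\begin{theorem}[Corvino--Schoen; Chru\'sciel--Delay]\label{deform}
Let $m\geq3$, let $\Omega\subset\R^m$ be a bounded connected open set with smooth boundary, and let $Z\subset\Omega$ be compact. Let $\dat_0$ be smooth data on $\overline\Omega$, not necessarily vacuum, without nonzero KIDs on $\Omega$. Let $j\in\N$ and $\eta>0$. Assume that $\dat$ is sufficiently close to $\dat_0$ in $C^\infty(\overline\Omega)$, and that the pair $f$ of a function and a $1$-form is supported in $Z$ and sufficiently small in $C^\infty$. Then there is a pair $\beta$ of smooth symmetric $2$-tensor fields on $\R^m$, vanishing outside $\Omega$, such that $\|\beta\|_{C^j}<\eta$ and
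\[
\Phi(\dat+\beta)=\Phi(\dat)+f\quad\text{on }\Omega .
\]
\end{theorem}

\end{document}
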